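\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\def\RR{\mathbb R}\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\HH{\mathbb H}
\def\cO{\mathcal O}\def\g{\mathfrak g}\def\h{\mathfrak h}
\def\p{\mathfrak p}\def\m{\mathfrak m}\def\z{\mathfrak z}
\def\Hom{\operatorname{Hom}}\def\Def{\operatorname{Def}}
\def\pr{\operatorname{pr}}

\begin{document}

\title{Singularities of deformation spaces at the hyperbolic structure: obstructions of arbitrarily high order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a cocompact lattice of isometries of $\HH^n$, with $n\ge4$. By exhibiting quadratic obstructions, Johnson and Millson showed that the conformal and projective deformation spaces of $\Gamma$ can be singular at the hyperbolic structure. We prove that, in every dimension $n\geq 4$, these singularities need not be quadratic. In dimension four we construct lattices whose conformal deformations meet obstructions of arbitrarily high order, and closed manifolds whose conformal deformation space is not even weighted homogeneous at the hyperbolic structure.
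\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction.}

Let $\Gamma\subset O(n,1)$ be a cocompact lattice, and let $\rho_0$ be its inclusion in a larger group $G$. When $G=O(n+1,1)$, the germ of $\Hom(\Gamma,G)$ at $\rho_0$ governs the flat conformal structures on $\HH^n/\Gamma$ near the hyperbolic one. When $G=SL(n+1,\RR)$, it governs the projective structures. For a compact K\"ahler manifold, Goldman and Millson \cite{GM} deduced from formality that the representation variety is a quadratic cone at the monodromy of any polarized variation of Hodge structure. This covers, for instance, the inclusion of a cocompact lattice of $SU(n,1)$ in $SU(n+1,1)$. The problem we settle is whether the same holds for real hyperbolic lattices in dimension $n\geq4$: \emph{is the singularity of $\Hom(\Gamma,G)$ at $\rho_0$ always quadratic?}

That there can be a singularity was discovered by Johnson and Millson \cite{JM}. They showed that, for $n\ge4$, a cup product may prevent one from bending simultaneously along two intersecting totally geodesic hypersurfaces. This obstruction is quadratic. Kapovich and Millson \cite{KM}, using linkages, found non-quadratic singularities for closed hyperbolic $3$-manifolds at other representations, namely an irreducible one in $SO(3)$ and the trivial one. Cooper, Long and Thistlethwaite \cite{CLT} found by computer $3$-manifolds with non-integrable infinitesimal projective deformations. Bending along branched hypersurfaces goes back to Apanasov, and its first order theory is developed by Bart and Scannell \cite{BS} and, in all dimensions, by Monroe \cite{Mo}. A survey of the local theory is in \cite[Section 11]{Ka}. As far as we know, for $n\ge4$ no obstruction beyond the cup product had been found at $\rho_0$.

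In Section \ref{cubic} we answer the question in the negative. For every $n\ge4$, each cocompact arithmetic lattice of simplest type has a torsion-free subgroup of finite index with a non-quadratic singularity at $\rho_0$ (Theorem \ref{thmA}). This holds in conformal, anti-de Sitter, projective and complex hyperbolic geometry. The first two obstructions to a branched bending are the area and the moment of certain plane polygons, and we make the first vanish but not the second.

The rest of the paper shows that, for $n=4$ and $G=O(5,1)$, two natural weakenings of quadraticity fail as well. In Section \ref{blocks} we give an exact presentation of the local ring at $\rho_0$ for orbifolds assembled from two rigid polytopes. In Section \ref{high} we use it to find, for every $r$, a cocompact lattice with an infinitesimal deformation that extends to order $r$ and is obstructed at a later order (Theorem \ref{thmB}). In Section \ref{weights} we produce closed hyperbolic $4$-manifolds for which the germ at $\rho_0$ is not weighted homogeneous (Theorem \ref{thmC}).

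\begin{rem}
The lattices of Theorem \ref{thmB} contain reflections, and we do not know whether that theorem holds for torsion-free lattices. Theorems \ref{thmA} and \ref{thmC} are about manifolds.
\end{rem}

\section{Notation}

We use the hyperboloid model $\HH^n\subset\RR^{n,1}$ and write $\RR^{n+1,1}=\RR^{n,1}\oplus\RR e$, with $e$ a unit vector. The Lie algebra of $G$ has a symmetric decomposition $\g=\h\oplus\p$, where $\h=\mathfrak{so}(n,1)$. To a unit spacelike vector $\nu\in\RR^{n,1}$ we attach the \emph{bending vector} $\beta(\nu)\in\p$. In the conformal case, $\beta(\nu)$ is the infinitesimal rotation $\nu\mapsto e$, $e\mapsto-\nu$. In the projective case, $\beta(\nu)=\langle\nu,\cdot\rangle\nu-\frac1{n+1}\mathrm{Id}$.

The space $\Hom(\Gamma,G)$ is always taken with its scheme structure. For an Artin local $\RR$-algebra $R$ with residue field $\RR$, let $G^0_R$ be the kernel of $G(R)\to G(\RR)$. Let $\Def_\Gamma(R)$ be the set of lifts $\Gamma\to G(R)$ of $\rho_0$, modulo $G^0_R$. By Borel density $H^0(\Gamma,\g)=0$, so $G_R^0$ acts freely on lifts. Hence $\Def_\Gamma$ is prorepresented by a complete local ring $\cO_\Gamma$, with tangent space $H^1(\Gamma,\g)$. The completed local ring of $\Hom(\Gamma,G)$ at $\rho_0$ is a power series ring $\cO_\Gamma[[z]]$ in $\dim G$ variables.

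A class in $H^1(\Gamma,\g)$ \emph{extends to order $r$} if it comes from $\Def_\Gamma(\RR[\epsilon]/\epsilon^{r+1})$. A germ is \emph{quadratic} if, in suitable formal coordinates, its ideal is generated by homogeneous quadrics. It is \emph{weighted homogeneous} if, in suitable formal coordinates with positive integer weights, its ideal is generated by weighted homogeneous polynomials. A tangent vector to a quadratic cone which extends to order $2$ annihilates the quadrics, and so spans a line of the cone. Therefore:
\begin{equation}\label{test}
\text{\emph{on a quadratic germ, a vector that extends to order $2$ extends to every order.}}
\end{equation}

\section{Branched bending and the cubic obstruction}\label{cubic}

Let $k$ be a totally real number field, and let $q$ be a quadratic form over $k$, of signature $(n,1)$ at one real place and definite at the others. A lattice commensurable with $SO(q,\cO_k)$ is \emph{arithmetic of simplest type}. This section is devoted to the following result.

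\begin{theorem}\label{thmA}
Let $n\ge4$, and let $\Gamma\subset SO^+(n,1)$ be a cocompact arithmetic lattice of simplest type. Let $G$ be one of $SO(n+1,1)$, $SO(n,2)$, $SL(n+1,\RR)$, $SU(n,1)$. Then there are a torsion-free subgroup $\Gamma'\subset\Gamma$ of finite index and a class in $H^1(\Gamma',\g)$ which extends to order $2$ but not to order $3$. In particular $\Hom(\Gamma',G)$ is not quadratic at $\rho_0$.
\end{theorem}

\subsection{The obstruction}
Let $M$ be a closed hyperbolic $n$-manifold. We denote the flat bundles on $M$ associated with $\g,\h,\p$ by the same letters.

\begin{lem}\label{massey}
Let $a\in\Omega^1(M,\p)$ and $b\in\Omega^1(M,\h)$ satisfy $da=0$ and $db+\frac12[a,a]=0$. If $[a,b]$ is not exact, the class of $a$ extends to order $2$ but not to order $3$.
\end{lem}

\begin{proof}
Deformations of $\rho_0$ correspond to gauge classes of solutions of $d\omega+\frac12[\omega,\omega]=0$ \cite[Section 6]{GM}. The form $\epsilon a+\epsilon^2b$ is a solution to order $2$. After a gauge transformation, a solution to order $3$ would be $\epsilon a+\epsilon^2(b+c)+\epsilon^3\omega_3$, with $dc=0$ and $d\omega_3+[a,b+c]=0$. Taking $\p$-components, $[a,b]+[a,c_\h]$ would be exact. But $c_\h$ is exact, because $H^1(M,\h)=0$ by Weil's theorem \cite{We}. So $[a,b]$ would be exact.
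\end{proof}

The Lie algebras $\mathfrak{so}(n,2)$ and $\mathfrak{su}(n,1)$ are obtained from the conformal and projective ones by replacing $\p$ with $i\p$. The hypotheses of the lemma pass from $(a,b)$ to $(ia,-b)$. We may therefore restrict to the conformal and projective cases.

\subsection{Hypersurfaces with a common axis}
Passing to finite index, we assume that $\Gamma\subset SO(q,\cO_k)$ is neat. The stabilizer in $\Gamma$ of a $k$-rational totally geodesic subspace of $\HH^n$ then acts cocompactly on it and fixes all its normal vectors in $\RR^{n,1}$. We need two separability theorems. Quasiconvex subgroups of $\Gamma$ are closed in the profinite topology \cite{BHW}, and consequently so are products of two such subgroups \cite{Mi}.

The next lemma is a virtual amalgamation of the kind studied in \cite{Gi}. We include a proof.

\begin{lem}\label{axis}
Let $\Pi_1,\dots,\Pi_6$ be distinct rational hyperplanes containing a rational subspace $\Lambda\subset\HH^n$ of codimension $2$. There is a subgroup $\Gamma_0\subset\Gamma$ of finite index such that, in $M_0=\HH^n/\Gamma_0$, the images $S_i$ of $\Pi_i$ and $P$ of $\Lambda$ are embedded, and $S_i\cap S_j=P$ for $i\ne j$.
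\end{lem}

\begin{proof}
Identify $\Lambda^\perp$ with $\CC$. Write the projection of $x\in\HH^n$ to $\Lambda^\perp$ as $\sinh r\,e^{i\theta}$, so that $r=d(x,\Lambda)$. The hyperplane $\Pi_i$ is given by $\theta\equiv\theta_i$ modulo $\pi$. Let $3\eta$ be the least angle between two of the $\Pi_i$. The nearest point projection $\pr_i$ to $\Pi_i$ satisfies
\[
\tanh d(\pr_ix,\Lambda)=\tanh r\,|\cos(\theta-\theta_i)|.
\]
Fix $L$ so large that on $U_i=\{x: d(\pr_ix,\Lambda)>L\}$ the angle $\theta$ is within $\eta$ of $\theta_i$ modulo $\pi$. Then $U_i$ misses $U_j\cup\Pi_j$ for $j\neq i$.

Let $C$ be the stabilizer of $\Lambda$. The elements $g$ with $d(\Lambda,g\Lambda)\le2L$ form finitely many double cosets of $C$. By separability, the stabilizer of $\Pi_i$ has a subgroup $\Gamma_i\supset C$ of finite index with $d(\Lambda,g\Lambda)>2L$ for all $g\in\Gamma_i\smallsetminus C$. Such a $g$ maps the complement of $U_i$ into $U_i$.

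Let $\Delta$ be the group generated by the $\Gamma_i$. An element of $\Delta$ outside $\Gamma_j\Gamma_i$ lies in $\Gamma_jg_1\cdots g_l\Gamma_i$, where $l\ge1$, $g_a\in\Gamma_{i_a}\smallsetminus C$, and consecutive terms of $i_0=j,i_1,\dots,i_l,i_{l+1}=i$ are distinct. Then $g_1\cdots g_l\Pi_i\subset U_{i_1}$, which misses $\Pi_j$. So, for $\delta\in\Delta$, the hyperplane $\delta\Pi_i$ meets $\Pi_j$ only if $\delta\in\Gamma_j\Gamma_i$. It follows that the compact manifolds $\Pi_i/\Gamma_i$ embed in $\HH^n/\Delta$, and meet pairwise exactly along the embedded manifold $\Lambda/C$.

We check that $Y=\bigcup_i\Delta\Pi_i$ is quasiconvex. Suppose that a geodesic segment attains its minimal distance $r_0>0$ from $\Lambda$ at $x_0$. It lies on the far side of the hyperplane through $x_0$ orthogonal to the perpendicular from $\Lambda$ to $x_0$. Hence $\cos(\theta-\theta(x_0))\ge\tanh r_0$ along it. Thus a segment whose endpoints have angles differing by at least $\eta$ passes within a distance $r_1=r_1(\eta)$ of $\Lambda$.

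Now take $x\in\Pi_j$ and $y\in g_1\cdots g_l\Pi_i$ as above, also allowing $l=0$ when $i\ne j$. Put $\delta_a=g_1\cdots g_a$. For $0\le a\le l$ we have
\[
\delta_a^{-1}x\in U_{i_a}\cup\Pi_{i_a},\qquad \delta_a^{-1}y\in U_{i_{a+1}}\cup\Pi_{i_{a+1}}.
\]
So $[x,y]$ contains a point $p_a$ within $r_1$ of $\delta_a\Lambda$. Any two consecutive points of $x,p_0,\dots,p_l,y$ are within $r_1$ of a single hyperplane of $Y$, and so is the segment between them. These segments cover $[x,y]$, which proves that $Y$ is quasiconvex.

Since $Y/\Delta$ is compact, $\Delta$ is quasiconvex, hence separable. By Scott's criterion \cite{Sc}, the compact set $Y/\Delta$ embeds in a finite cover of $\HH^n/\Gamma$.
\end{proof}

We now fix a rational $\Lambda$ and six rational hyperplanes through it, with angles $\theta_1,\dots,\theta_6$ close to
\[
0,\quad \pi/4,\quad \pi/2,\quad 3\pi/4,\quad 7\pi/12,\quad 2\pi/3 .
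\]
Put $u_j=e^{i\theta_j}$, $\nu_j=iu_j$ and $\beta_j=\beta(\nu_j)$.

Let $J\in\h$ generate the rotations of $\Lambda^\perp$, and let $\z\subset\p$ be the span of the $\beta(\nu)$ with $\nu\in\Lambda^\perp$. In the conformal case $\z\cong\CC$, with $\beta(\nu)\mapsto\nu$. In the projective case $\z\cong\CC\oplus\RR$, with $\beta(\nu)\mapsto(\nu^2,1)$, and the summand $\RR$ commutes with $\z$ and with $J$. Let $\hat v$ denote the component of $v\in\z$ in $\CC$. In both cases there are non-zero real constants $\kappa,\kappa'$ with
\begin{equation}\label{br}
[v,v']=\kappa\det(\hat v,\hat v')J,\qquad [v,J]=\kappa'\,i\hat v .
\end{equation}
The elements of $\z\oplus\RR J$ define parallel sections of $\g$ near $P$. Set $\xi=[\beta_4,J]$.

\begin{lem}\label{nonzero}
One can choose $\Gamma_0$ so that the Thom class of $P$, tensored with $\xi$, is non-zero in $H^2(M_0,\p)$.
\end{lem}

\begin{proof}
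As in \cite{JM}, we intersect with a totally geodesic surface. Let $K$ be the Killing form. For a unit vector $\nu$, the number $K(\beta(\nu),\xi)$ is a non-zero multiple of $\langle\nu,u_4\rangle$ in the conformal case, and of $\langle\nu,u_4\rangle\langle\nu,\nu_4\rangle$ in the projective case.

Take a generic unit tangent vector $\nu$ at a point of $\Lambda$. The hyperplane $\nu^\perp$ is transverse to $\Lambda$, so it contains a hyperbolic $2$-plane $\Sigma$ meeting $\Lambda$ transversally in one point. After a small perturbation of $\Sigma$ and $\nu$, the plane $\Sigma$ is rational and still $K(\beta(\nu),\xi)\neq0$.

Let $\Gamma_\Sigma$ and $C$ be the stabilizers of $\Sigma$ and $\Lambda$. The $g\in\Gamma$ with $\Sigma\cap g\Lambda\ne\emptyset$ form finitely many double cosets $\Gamma_\Sigma gC$, each closed in the profinite topology. Some subgroup of finite index therefore meets only the trivial one. Apply Lemma \ref{axis} to that subgroup to obtain $\Gamma_0$.

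Pair our class with the closed oriented surface $\Sigma/(\Gamma_\Sigma\cap\Gamma_0)$, equipped with the parallel section $\beta(\nu)$. The group $\Gamma_\Sigma$ preserves $\nu$ and the orientation of $\Sigma$, and $C$ preserves $\xi$ and the coorientation of $\Lambda$. Hence all intersection points contribute the same number $\pm K(\beta(\nu),\xi)$, and the total is non-zero.
\end{proof}

\subsection{Area and moment}
A closed curve in $\z$ bounds a map $f:D\to\z$ of the disc. Let $d\mathcal A$ be the area form of $\CC$. We call $\int_D\hat f^*d\mathcal A$ the \emph{area} of the curve and $\int_D\hat f\cdot\hat f^*d\mathcal A\in\CC$ its \emph{moment}. Both depend only on the curve, and both are additive on cycles.

Choose real multiples $v_j$ of $\beta_j$, for $1\leq j\leq4$, with $\sum v_j=0$ and $v_4\neq0$, such that the polygon with successive sides $v_1,\dots,v_4$ has area $\mathcal A_0\ne0$. In the conformal case take $v_1=0$, which gives a triangle. In the projective case the coefficients can be taken close to $(1,-1,1,-1)$, and the projected polygon is close to a square.

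For $y\in\z$, let $\mathcal P(y)$ be the polygon starting at $0$ with sides
\[
v_1,\ v_2,\ v_3,\ y,\ v_4,\ -y .
\]
As a cycle, it is the sum of $\mathcal P(0)$ and of the parallelogram with vertices $0,-v_4,y-v_4,y$. Its area is thus $\mathcal A_0-\det(\hat v_4,\hat y)$.

The vectors $\hat\beta_4,\hat\beta_5,\hat\beta_6$ are pairwise independent. So there are non-zero $y\in\RR\beta_5$ and $y'\in\RR\beta_6$ such that $\mathcal P(y)$ and $\mathcal P(y')$ have area zero. Their moments satisfy
\begin{equation}\label{moment}
\mu(\mathcal P(y))-\mu(\mathcal P(y'))=-\tfrac12\mathcal A_0\,(\hat y-\hat y')\in\RR\hat\beta_4\smallsetminus\{0\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmA}]
The function $s_j=\langle x,\nu_j\rangle$ and the parallel section $\beta_j$ are defined near $S_j\subset M_0$. A thin tube $T$ around $P$ is a product $P\times D$, with $D$ a disc in $\Lambda^\perp$.

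Take a real line bundle on $M_0$ with a section vanishing simply along $S_1,\dots,S_4$ and nowhere else. Let $\pi:M\to M_0$ be the associated double cover. The section becomes a function $\psi$ on $M$, odd under the deck transformation. The preimage of $T$ consists of two tubes $T_\pm$, and on $T_\pm$ the function $\psi$ has the sign of $\pm s_1s_2s_3s_4$.

On $\pi^{-1}(S_j\smallsetminus P)$ let $\varepsilon_j$ be the sign of $\psi$ on the side $s_j>0$. It is locally constant. We multiply it by a global sign so that $\varepsilon_j=1$ on the ray $u_j$ of $T_+$. Its values on the rays $(u_j,-u_j)$ are then
\[
\begin{array}{c|cc}
&T_+&T_-\\\hline
j\le4&(+,-)&(-,+)\\
j=5,6&(+,+)&(-,-)
\end{array}
\]
Put $v_5=y$ and $v_6=y'$. For $j\le5$ give the weight $v_j$ to $\{\varepsilon_j=1\}$, and give the weight $v_6$ to $\{\varepsilon_6=-1\}$.

Let $\chi$ be a smooth function rising from $0$ to $1$ in a very short interval around $0$. Outside the tubes of half the radius, define $a=v_j\,d\chi(s_j)$ near each weighted piece, and $a=0$ elsewhere. These contributions have disjoint supports. Along the boundary of the disc $D$, a primitive of $a$ traces $\mathcal P(y)$ in $T_+$ and $-\mathcal P(y')$ in $T_-$. Both polygons are closed. So $a$ extends to a closed form on $M$, equal on $T_\pm$ to $df_\pm$ for smooth maps $f_\pm:D\to\z$ bounding these polygons.

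The form $\frac12[a,a]$ is supported in the interior of the tubes. By \eqref{br} it equals $\kappa J\hat f_\pm^*d\mathcal A$ there. Since the areas vanish, there are compactly supported $1$-forms $\eta_\pm$ on the open disc with $d\eta_\pm=-\kappa\hat f_\pm^*d\mathcal A$. Let $b=J\eta_\pm$ on $T_\pm$, and $b=0$ elsewhere. Then $db+\frac12[a,a]=0$.

On $T_\pm$ the form $[a,b]$ is pulled back from $D$, and Stokes' theorem gives
\[
\int_D[a,b]=\kappa' i\int_Dd\hat f_\pm\wedge\eta_\pm=\kappa\kappa' i\int_D\hat f_\pm\cdot\hat f_\pm^*d\mathcal A .
\]
Negating a polygon negates its moment. By \eqref{moment}, the sum over the sheets $\pi_*[a,b]$ therefore represents a non-zero multiple of the class in Lemma \ref{nonzero}. So $[a,b]$ is not exact on some component of $M$. We conclude by Lemma \ref{massey} and \eqref{test}.
\end{proof}

\begin{rem}
By \cite{GM}, it follows that the differential graded Lie algebra $\Omega^\bullet(\HH^n/\Gamma',\g)$ is not formal.
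\end{rem}

\section{Orbifolds made of rigid blocks}\label{blocks}

The preceding argument needs no knowledge of the other classes in $H^1(\Gamma',\g)$. At higher order these classes could cancel an obstruction, so we turn to lattices whose deformations can all be described. From now on $n=4$, $G=O(5,1)$, and $\phi=2\cos(\pi/5)$, so that $\phi^2=\phi+1$.

\subsection{Two truncated simplices}
We use two polytopes obtained from simplices by polar truncation, a classical source of reflection groups (see e.g.\ \cite{IH}). Index rows and columns by $0,\dots,4$. Let $G_A$ be the circulant matrix with first row $(2,-\phi,0,0,-\phi)$. Then $(6+2\phi)G_A^{-1}$ is circulant with first row $(3,-1,-\phi^3,-\phi^3,-1)$. Let
\[
G_B=\begin{pmatrix}
2&-1&-1&-1&-1\\
-1&2&-\phi&0&0\\
-1&-\phi&2&-\phi&0\\
-1&0&-\phi&2&-\phi\\
-1&0&0&-\phi&2
\end{pmatrix}.
\]
Direct multiplication shows that
\[
(6+2\phi)G_B^{-1}=\begin{pmatrix}
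3\phi^{-2}&-2\phi^{-1}&-\sqrt5&-\sqrt5&-2\phi^{-1}\\
-2\phi^{-1}&4&0&-2\phi&-2\phi\\
-\sqrt5&0&3-\phi&-\phi^2&-2\phi\\
-\sqrt5&-2\phi&-\phi^2&3-\phi&0\\
-2\phi^{-1}&-2\phi&-2\phi&0&4
\end{pmatrix}.
\]
The principal submatrix of $G_A$ on $\{0,2,3\}$ and that of $G_B$ on $\{0,1,4\}$ are positive definite. The complementary $2\times2$ submatrices of the inverses are indefinite. So both matrices have signature $(4,1)$.

Realize either of them as the Gram matrix of a basis $m_0,\dots,m_4$ of $\RR^{4,1}$, with dual basis $m_i^*$. Consider the cone
\[
\langle x,m_i\rangle\ge0,\qquad\langle x,m_i^*\rangle\le0,\qquad i=0,\dots,4 .
\]
The ten vectors $m_i,-m_i^*$ are spacelike, and their Gram matrix is indecomposable with non-positive entries off the diagonal. By \cite[Theorems 2.1 and 3.1]{Vi}, the cone defines an acute-angled polyhedron in $\HH^4$ with ten facets, and a set of facets meets exactly when its Gram matrix is positive definite. We call the two polyhedra the \emph{blocks} $A$ and $B$.

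The blocks are compact. Indeed, on the cone,
\[
\langle x,x\rangle=\sum_i\langle x,m_i\rangle\langle x,m_i^*\rangle\le0 .
\]
Equality at some $x\ne0$ would force a principal minor of the inverse matrix to vanish. Those of size $1$ and $2$ are visibly non-zero. The larger ones are non-zero multiples of the complementary principal minors of $G_A$ or $G_B$, which have size at most $2$ and are positive.

We call the facet in $m_i^\perp$ \emph{mirror $i$}, and the facet in $(m_i^*)^\perp$ \emph{wall $i$}. A non-empty intersection of two walls is a \emph{corner}. The following facts can be read from the matrices.

\begin{enumerate}
\item Any two mirrors meet, at an angle $\pi/2$, $\pi/3$ or $\pi/5$.
\item Wall $i$ meets mirror $j$ orthogonally for $j\ne i$. It misses mirror $i$, because $\langle m_i^*,m_i^*\rangle<1/2$.
\item No three walls meet, since the orthogonal complement of their normals is positive definite.
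\item The corners of $A$ are $(j,j+1)$, for $j\in\ZZ/5$, with angle $\arccos(1/3)$.
\item The corners of $B$ are $(1,4)$, with angle $\pi/5$; $(1,2)$ and $(3,4)$, with angle $\pi/2$; and $(0,1)$ and $(0,4)$, with angle $\arccos(1/\sqrt3)$.
\end{enumerate}

Each wall of $A$, and wall $0$ of $B$, is bounded by four mirrors and two corners. In both cases the mirrors form a path with three angles $\pi/5$, and each corner is the common perpendicular of three consecutive mirrors. These walls are therefore isometric. For each $j\in\ZZ/5$, glue a copy $B_j$ of $B$ along its wall $0$ to wall $j$ of $A$, matching mirror $i$ of $B_j$ with mirror $j+i$ of $A$ for $i=1,\dots,4$. Call the result $Q$. Since
\[
2\arccos(1/\sqrt3)+\arccos(1/3)=\pi ,
\]
wall $1$ of $B_j$ and wall $4$ of $B_{j+1}$ lie in one hyperplane. We call them the two \emph{halves} of the \emph{long wall} $F_j$ of $Q$. The long walls $F_{j-1}$ and $F_j$ meet at the angle $\pi/5$, along the corner $(1,4)$ of $B_j$. Walls $2$ and $3$ of the $B_j$ are the \emph{short walls}. Each short wall contains exactly one corner, and that corner is right-angled. Each half of a long wall contains exactly one right-angled corner.

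\subsection{The local ring}
Glue finitely many blocks along all their walls, in pairs, by isometries taking mirrors to mirrors. Suppose that the result is connected, and that around each corner the total angle is $2\pi$ and the return map is the identity. By (1)--(3), we obtain a closed hyperbolic orbifold $\HH^4/\Gamma$ whose reflecting locus is the union of the mirrors.

Attach a variable $t_W$ to each wall $W$ of this orbifold. Given a corner, let $W_1,\dots,W_l$ be the walls crossed in going once around a lift of it. Let $\nu_1,\dots,\nu_l$ be their unit normals in the direction of travel. The \emph{corner relation} is
\begin{equation}\label{corner}
\exp\bigl(t_{W_1}\beta(\nu_1)\bigr)\cdots\exp\bigl(t_{W_l}\beta(\nu_l)\bigr)=1 .
\end{equation}
It takes place in the group $SO(3)$ of the space spanned by $e$ and the normal plane of the corner. It depends only on the angles between the walls, and not on the starting point or the direction of travel.

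\begin{prop}\label{ring}
The ring $\cO_\Gamma$ is the quotient of $\RR[[t_W]]$ by the corner relations.
\end{prop}

\begin{proof}
The lifts of the walls cut $\HH^4$ into chambers. The stabilizer $\Gamma_C$ of a chamber $C$ is generated by the reflections in the five mirrors of a block in $C$. Let $\rho:\Gamma\to G(R)$ lift $\rho_0$.

We claim that there is a unique $g_C\in G_R^0$ with $\rho(\gamma)=g_C\gamma g_C^{-1}$ for all $\gamma\in\Gamma_C$. Representations of finite groups are rigid. So $\rho$ sends the reflection in $m_i$ to the reflection in a unique lift $\tilde m_i$ of square $2$. By (1), any two of the reflections generate a finite group, so $\langle\tilde m_i,\tilde m_j\rangle=\langle m_i,m_j\rangle$. Let $\tilde e$ be the unit lift of $e$ orthogonal to all the $\tilde m_i$. Then $g_C$ must send $m_i$ to $\tilde m_i$ and $e$ to $\tilde e$, and this prescription defines an isometry. This proves the claim. Uniqueness gives $g_{\gamma C}=\rho(\gamma)g_C\gamma^{-1}$ for all $\gamma\in\Gamma$.

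Let $C,C'$ be adjacent along a wall with unit normal $\nu$ pointing into $C'$. By (2), their stabilizers share four reflections, whose normals span the orthogonal complement of $\nu$ and $e$. Hence $g_C^{-1}g_{C'}=\exp(t\beta(\nu))$ for a unique $t$ in the maximal ideal of $R$. This $t$ is symmetric in $C,C'$ and invariant under $\Gamma$. We get elements $t_W$, unchanged when $\rho$ is conjugated by $G_R^0$. They satisfy \eqref{corner}, since the product telescopes.

Conversely, take a solution $(t_W)$ and fix a chamber $C_0$. Define $g_C$ as the product of the $\exp(t_W\beta(\nu))$ along a generic path from $C_0$ to $C$. The space $\HH^4$ is simply connected, and by (3) the lifted corners are disjoint planes. So \eqref{corner} makes $g_C$ independent of the path. We have $g_{\gamma C}=g_{\gamma C_0}\gamma g_C\gamma^{-1}$, and therefore $\rho(\gamma)=g_{\gamma C_0}\gamma$ is a homomorphism. The two constructions are mutually inverse on conjugacy classes.
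\end{proof}

\subsection{Two corner relations}
Consider first a corner with four right angles, and variables $t,s,t',s'$ in cyclic order. Let $T,S,T',S'$ be the tangents of their halves. In quaternions, \eqref{corner} reads
\[
(1+T\mathbf i)(1+S\mathbf j)=(1+S'\mathbf j)(1+T'\mathbf i).
\]
It is thus equivalent to
\begin{equation}\label{wire}
t=t',\qquad s=s',\qquad ts=0 .
\end{equation}

Next, put $\delta=2\pi/5$. Suppose that all variables at a corner vanish except $t_1,\dots,t_4$, which belong to walls leaving the corner in the directions $u_j=e^{ij\delta}$. Then \eqref{corner} becomes
\begin{equation}\label{fourbar}
R_1R_2R_3R_4=1,
\end{equation}
where $R_j$ is the rotation by $t_j$ about $u_j$. This is a spherical four-bar linkage, and the computation that follows is familiar from paper folding \cite{Hu}.

From \eqref{fourbar} we get
\[
\langle u_1,R_2u_3\rangle=\langle u_1,R_4^{-1}u_3\rangle,\qquad
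\langle R_2^{-1}u_1,R_3u_4\rangle=\langle u_1,u_4\rangle .
\]
Written out, these equations are
\begin{gather*}
\sin\delta\,(1-\cos t_2)=\sin2\delta\,(1-\cos t_4),\\
\cos\delta\,(3-\cos t_2-\cos t_3-\cos t_2\cos t_3)+\sin t_2\sin t_3=0 .
\end{gather*}
Put $T_j=\tan(t_j/2)$. Since $2\cos\delta=\phi^{-1}$, they become, up to units,
\begin{align}
\sin^2(t_4/2)-\phi\sin^2(t_2/2)&=0,\label{opp}\\
T_2^2+2\phi T_2T_3+T_3^2+T_2^2T_3^2&=0.\label{adj}
\end{align}

\begin{lem}\label{elim}
Relation \eqref{fourbar} is equivalent to \eqref{opp}, together with equations expressing $t_1,t_3$ as power series in $t_2,t_4$. It is also equivalent to \eqref{adj}, together with equations expressing $t_1,t_4$ as power series in $t_2,t_3$.
\end{lem}

\begin{proof}
Taking the logarithm of \eqref{fourbar} gives three equations, with linear part $\sum t_ju_j=0$. Any two of the $u_j$ are independent. So two of the equations eliminate any two chosen variables, and leave a single equation of order at least $2$ in the other two. The left side of \eqref{opp}, respectively \eqref{adj}, is a multiple of that equation and has order exactly $2$. The factor is therefore a unit.
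\end{proof}

Equation \eqref{opp} has the two branches $t_2=\pm f(t_4)$, where
\[
f(t)=2\arcsin\bigl(\phi^{-1/2}\sin(t/2)\bigr).
\]
Equation \eqref{adj} has the two branches
\[
T_3=T_2\,\frac{-\phi\pm\sqrt{\phi-T_2^2}}{1+T_2^2}.
\]
We write the one with the upper sign as $t_3=g(t_2)$. For each equation, the branches are graphs of odd real power series with distinct non-zero slopes. The equation is, up to a unit, the product of the equations of its two branches.

\section{Obstructions of arbitrarily high order}\label{high}

\begin{theorem}\label{thmB}
For every odd $d\ge7$ there are a cocompact lattice $\Gamma$ of isometries of $\HH^4$ and a class in $H^1(\Gamma,\mathfrak{so}(5,1))$ which extends to order $d-1$ but not to order $d+2$.
\end{theorem}

We first find a word in $f$ and $g$ that is tangent to the identity to high order. We then build an orbifold on which a bending angle has to be a fixed point of this word.

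\subsection{Words tangent to the identity}
The use of iterated commutators below is standard in the theory of groups of germs \cite{Na}.

\begin{lem}\label{word}
For every odd $d\geq7$, some composition $w$ of the series $f^{\pm1},g^{\pm1}$ satisfies $w(t)=t+ct^d+\cdots$, with $c\ne0$.
\end{lem}

\begin{proof}
Odd series act on the coordinate $y=1/\sin^2(t/2)$, near $y=\infty$. In this coordinate $f(y)=\phi y$, and
\[
g(y)=\phi^3(y-1)+2\phi^{3/2}\sqrt{(y-1)(y-\phi)}=\lambda y+b_0+b_1y^{-1}+\cdots,
\]
with $\lambda>0$, $b_0=-\phi^3-\phi^{7/2}$ and $b_1=-\phi^{-1/2}/4$.

Let $h=g^{-1}fgf^{-1}$. Comparing coefficients in $g\circ h=f\circ g\circ f^{-1}$ gives
\[
h(y)=y+a_0+a_1y^{-1}+\cdots,\qquad a_0=\frac{(\phi-1)b_0}{\lambda}\neq0,\qquad a_1=\frac{(\phi^2-1)b_1}{\lambda}\neq0 .
\]
Its conjugate $\tilde h=fhf^{-1}$ is $y+\phi a_0+\phi^2a_1y^{-1}+\cdots$. Therefore
\[
h\circ\tilde h-\tilde h\circ h=(\phi^2-\phi)a_0a_1y^{-2}+\cdots .
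\]
So the commutator of $h$ and $\tilde h$ has the form $w_2=y+c_2y^{-2}+\cdots$, with $c_2\ne0$.

If $w_l=y+c_ly^{-l}+\cdots$ with $c_l\neq0$, then
\[
w_l\circ h-h\circ w_l=-la_0c_ly^{-l-1}+\cdots .
\]
The commutator of $w_l$ and $h$ is then a series $w_{l+1}$ of the same form. Being a commutator, $w_l$ has slope $1$ in the variable $t$. Since $y\sim4/t^2$, it equals $t+ct^{2l+3}+\cdots$ with $c\neq0$.
\end{proof}

\subsection{The orbifold of a word}\label{orb}
Write $w=f_m\circ\cdots\circ f_1$, with $f_k\in\{f^{\pm1},g^{\pm1}\}$. Here $m\ge3$, and at least one letter is $g^{\pm1}$. Set
\[
(i_k,o_k)=(4,2),\ (2,4),\ (2,3),\ (3,2)\qquad\text{for}\qquad f_k=f,\ f^{-1},\ g,\ g^{-1},
\]
respectively. Then $t_{o_k}=f_k(t_{i_k})$ on one branch of \eqref{fourbar}. We build the orbifold in three steps.

\smallskip
\emph{Sheets.} Let $\mathcal D$ be the dihedral group of order $10$, acting on $\ZZ/5$. It contains the reflections $\sigma_j(x)=j-x$ and the translation $\tau(x)=x+1$. For each $k\in\ZZ/m$, take copies $Q(k,\gamma)$ of $Q$, with $\gamma\in\mathcal D$. Glue $Q(k,\gamma)$ to $Q(k,\gamma\sigma_j)$ by the identity of $F_j$. We call the result the $k$-th \emph{sheet}.

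Since $\sigma_j\sigma_{j-1}=\tau$, there are ten copies of $Q$ around each corner $F_{j-1}\cap F_j$, with total angle $2\pi$. The sheet contains five copies of $F_0$. Let $F(k,i)$ be the one between $Q(k,\tau^i)$ and $Q(k,\tau^i\sigma_0)$. Around each of the corners $F_{-1}\cap F_0$ and $F_0\cap F_1$, these five walls are spaced by the angle $\delta$, in the cyclic order of $i\in\ZZ/5$ or its reverse.

\smallskip
\emph{Connections.} Let $S$ be wall $2$ of $B_0$. It is a short wall, orthogonal to the half of $F_0$ that lies in $B_0$. By the identity of $S$, glue
\[
Q(k,\tau^{o_k})\ \text{ to }\ Q(k+1,\tau^{i_{k+1}}),\qquad
Q(k,\tau^{o_k}\sigma_0)\ \text{ to }\ Q(k+1,\tau^{i_{k+1}}\sigma_0).
\]
This creates a corner with four right angles, at which $F(k,o_k)$ is opposite to $F(k+1,i_{k+1})$.

\smallskip
\emph{Doubling.} The unglued short walls meet in pairs at the angle $\pi$, so they form a totally geodesic boundary. Take the double along this boundary.

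\smallskip
Every corner now has total angle $2\pi$. All gluings between copies of $Q$ are identity maps, so the return maps are trivial. We obtain a closed connected orbifold $\HH^4/\Gamma_w$, to which Proposition \ref{ring} applies.

Call \emph{active} the halves of the walls $F(k,i)$ with $i\ne0$, in both copies of each sheet. All other halves of long walls are \emph{inactive}. Let $\cO'$ be the quotient of $\cO_{\Gamma_w}$ by the variables of the inactive halves.

Let $q_k(x_k,x_{k+1})$ be the left side of \eqref{opp} or \eqref{adj}, according to the letter $f_k$, with $t_{i_k}=x_k$ and $t_{o_k}=x_{k+1}$. Put
\[
Z=\RR[[x_1,\dots,x_m]]/(q_1,\dots,q_m),\qquad x_{m+1}=x_1 .
\]

\begin{lem}\label{retract}
There are local homomorphisms $\iota:Z\to\cO'$ and $\pi:\cO'\to Z$ with $\pi\iota=\mathrm{id}$. The map $\iota$ sends each $x_k$ to the variable of an active half, and $\pi$ kills the variables of the short walls.
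\end{lem}

\begin{proof}
In the first copy of the sheets, let $\iota(x_k)$ be the variable of the half of $F(k,i_k)$ lying in $B_0$. By \eqref{wire}, the corresponding half of $F(k,o_k)$ has variable $\iota(x_{k+1})$. In $\cO'$, the relation at the corner $F_{-1}\cap F_0$ of the $k$-th sheet is \eqref{fourbar}. It implies $q_k=0$, so $\iota$ is well defined.

By Lemma \ref{elim}, the values $t_{i_k}=x_k$ and $t_{o_k}=x_{k+1}$ extend to a solution $(t_1,\dots,t_4)$ of \eqref{fourbar} in $Z$. Define $\pi$ by giving the value $t_i$ to both halves of $F(k,i)$, in both copies of the sheet, and the value $0$ to every other wall. We check the three kinds of corners.

At a corner $F_{j-1}\cap F_j$, the relation is \eqref{fourbar} if $j=0,1$, and is trivial otherwise. At the corner between the two halves of a long wall, these halves are opposite and have the same value, while the other four walls have value $0$. So \eqref{corner} holds. At a right-angled corner, \eqref{wire} holds with $s=s'=0$.
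\end{proof}

Define a point $\mathbf x$ of $Z$ with values in $\RR[\epsilon]/\epsilon^d$ by $x_1=\epsilon$ and $x_{k+1}=f_k(x_k)$. This is consistent because $w(\epsilon)\equiv\epsilon$ modulo $\epsilon^d$. Let $\mathbf a\in\RR^m$ be its tangent vector. All coordinates of $\mathbf a$ are non-zero.

\begin{lem}\label{stop}
The vector $\mathbf a$ does not extend to order $d+1$ in $Z$, even over $\CC$.
\end{lem}

\begin{proof}
Suppose that it does. Up to a unit, $q_k$ is the product of $x_{k+1}-f_k(x_k)$ and of the equation of the other branch. The two slopes differ, so the second factor has order exactly $1$ in $\epsilon$. From $q_k\equiv0$ modulo $\epsilon^{d+2}$ we get $x_{k+1}\equiv f_k(x_k)$ modulo $\epsilon^{d+1}$. Hence $w(x_1)\equiv x_1$ modulo $\epsilon^{d+1}$, against Lemma \ref{word}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $\Gamma=\Gamma_w$. The composition $\mathbf x\circ\pi$ is a solution of the corner relations over $\RR[\epsilon]/\epsilon^d$. At each right-angled corner, the two halves of long walls are both active or both inactive. Wherever they are inactive, change the value on the two short walls from $0$ to $\epsilon$. Relation \eqref{wire} still holds, and a short wall enters no other relation. So we have a new solution, and its tangent class $\alpha$ extends to order $d-1$.

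Suppose that $\alpha$ is tangent to a solution over $\RR[\epsilon]/\epsilon^{d+3}$. The variable $t$ of any inactive half satisfies $ts=0$ with $s=\epsilon+\cdots$. Thus $t\equiv0$ modulo $\epsilon^{d+2}$. Modulo $\epsilon^{d+2}$, the solution therefore factors through $\cO'$. Composing with $\iota$, we extend $\mathbf a$ to order $d+1$ in $Z$. This contradicts Lemma \ref{stop}.
\end{proof}

\section{Weighted homogeneity}\label{weights}

Fix any of the lattices $\Gamma=\Gamma_w$ of Subsection \ref{orb}. By Selberg's lemma it has torsion-free, orientation-preserving normal subgroups of finite index. The next theorem thus applies to closed orientable hyperbolic $4$-manifolds.

\begin{theorem}\label{thmC}
Let $\Gamma'\subset\Gamma$ be a normal subgroup of finite index. Then the germ of $\Hom(\Gamma',O(5,1))$ at $\rho_0$ is not weighted homogeneous.
\end{theorem}

\begin{proof}
We complexify all rings, keeping their names. Call a derivation of a complete local ring \emph{positive} if it preserves the maximal ideal $\m$ and has positive real eigenvalues on $\m/\m^2$. Suppose that $\cO_{\Gamma'}[[z]]$ is weighted homogeneous.

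\begin{claim}\label{descend}
The ring $\cO_\Gamma[[z]]$ has a positive derivation.
\end{claim}

The finite group $\Phi=\Gamma/\Gamma'$ acts on $\Def_{\Gamma'}$. The class of $\rho$ is fixed exactly when, for every $\gamma\in\Gamma$, there is $g_\gamma\in G_R^0$ such that $g_\gamma\gamma$ conjugates $\rho(x)$ to $\rho(\gamma x\gamma^{-1})$ for all $x\in\Gamma'$. Such a $g_\gamma$ is unique, so $\gamma\mapsto g_\gamma\gamma$ is the unique lift of $\rho_0$ to $\Gamma$ that extends $\rho$. Hence $\Def_\Gamma$ is the fixed subfunctor. Letting $\Phi$ act trivially on $z$, we see that $\cO_\Gamma[[z]]$ is the quotient of $\cO_{\Gamma'}[[z]]$ by the ideal generated by the elements $\gamma u-u$. A $\Phi$-invariant derivation preserves this ideal. It is thus enough to find a $\Phi$-invariant positive derivation of $\cO_{\Gamma'}[[z]]$.

Let $\mathfrak l\subset\mathfrak{gl}(\m/\m^2)$ be the Lie algebra of linear parts of the derivations preserving $\m$. The linear part $E_0$ of the Euler derivation generates a one-dimensional algebraic torus. Let $H$ be the algebraic group generated by this torus and by the image of $\Phi$. Its Lie algebra is generated by the $\Phi$-conjugates of $E_0$, so it lies in $\mathfrak l$.

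Choose a maximal compact subgroup $K\subset H$ containing the image of $\Phi$, and a $K$-invariant Hermitian metric. The circle $\exp(i\RR E_0)$ is conjugate in $H$ to a subgroup of $K$. So some conjugate $E_1\in\mathfrak l$ of $E_0$ is Hermitian and positive definite. Lift $E_1$ to a derivation and average it over $\Phi$. The linear part of the average is again Hermitian and positive definite. This proves Claim \ref{descend}.

\begin{claim}\label{diag}
The ring $Z$ has a derivation $D$ with $Dx_k=c_kx_k$, where $c_k\in Z$ and $c_k(0)>0$.
\end{claim}

Let $E$ be a positive derivation of $\cO_\Gamma[[z]]$. Let $t$ be the variable of a half of a long wall, and let $s$ be the common variable of the two short walls at its right-angled corner. By Proposition \ref{ring} and \eqref{wire}, the only relation involving $s$ is $ts=0$. So $s$ is a free variable modulo $t$, and in particular it is not a zero divisor modulo $t$. From $sE(t)+tE(s)=0$ we deduce that $E(t)\in(t)$.

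Hence $E$ descends to $\cO'[[z]]$. Extend $\pi$ by $z\mapsto0$, and set $D=\pi E\iota$. This is a derivation of $Z$, because $\pi\iota=\mathrm{id}$, and it satisfies $Dx_k\in(x_k)$. By Lemma \ref{retract}, the variable $\iota(x_k)$ is non-zero in $\m/\m^2$. So it is an eigenvector of the linear part of $E$, with eigenvalue $c_k(0)$. This proves Claim \ref{diag}.

\smallskip
Let $I=(q_1,\dots,q_m)$, and let $V$ be the span of the quadratic parts of the $q_k$. Up to scalars, these quadratic parts are
\[
x_k^2+2\phi x_kx_{k+1}+x_{k+1}^2\quad\text{if }f_k=g^{\pm1},\qquad\qquad
x_k^2-\phi^{\pm1}x_{k+1}^2\quad\text{if }f_k=f^{\pm1}.
\]
They are linearly independent. Indeed, those of the first kind have distinct mixed monomials, and those of the second kind correspond to a proper subset of the edges of the cycle $\ZZ/m$. Thus $\dim V=m$. Moreover every element of $V$ vanishes at $\mathbf a$, because $\mathbf a$ extends to order $2$.

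Lift $D$ to a derivation of $\CC[[x]]$. It preserves $I$, so its linear part, which is diagonal with entries $c_k(0)$, preserves $V$. If $c_k(0)\ne c_{k+1}(0)$, the monomials in the quadratic part of $q_k$ would have distinct eigenvalues, and each of them would lie in $V$. This is impossible, since no monomial vanishes at $\mathbf a$. So the linear part of $D$ is a non-zero scalar.

A formal vector field with such a linear part has no resonances. After a change of coordinates tangent to the identity, it is a multiple of the Euler field. In the new coordinates $I$ is homogeneous, with $V$ as its part of degree $2$. The space $V$ injects into $I/\m I$, which has dimension at most $m$. By Nakayama's lemma, $V$ generates $I$.

Thus $Z$ is quadratic, and by \eqref{test} the vector $\mathbf a$ extends to every order. This contradicts Lemma \ref{stop}.
\end{proof}

\end{document}
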